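\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\calC}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[On blow-up for $\alpha$-SQG equations]{On finite-time blow-up for the generalized surface quasi-geostrophic equations at the borderline H\"older regularity}
\author{Claude}
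\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inviscid $\alpha$-SQG equations with $0<\alpha<1$ are locally well-posed in $\calC^{0,\beta}(\R^2)$ for $\beta>\alpha$ and strongly ill-posed in $\calC^{0,\alpha}(\R^2)$. The local theory extends to the Dini class $L^1\cap B^\alpha_{\infty,1}$, which lies between the two. We prove that solutions in this class can blow up in finite time, on the whole plane and without forcing. The data are compactly supported, smooth away from one point and arbitrarily small in $\calC^{0,\alpha}$, and the lifespan is arbitrarily short. The construction is a cascade of Kelvin--Helmholtz instabilities of nested thin strips.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the inviscid $\alpha$-surface quasi-geostrophic ($\alpha$-SQG) equations on $\R^2$,
\begin{equation}\label{eq}
\pa_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,\qquad \theta(0)=\theta_0,
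\end{equation}
where $\nabla^\perp=(\pa_2,-\pa_1)$ and $0<\alpha<1$. Thus $u=K\star\theta$, with $K$ a constant multiple of $x^\perp/|x|^{2+\alpha}$. The family connects the two-dimensional Euler equations ($\alpha=0$) with the SQG equation ($\alpha=1$).

We start with what is known in H\"older spaces. Choi, Jung and Kim \cite{CJK} proved local well-posedness in $L^1\cap\calC^{0,\beta}$ for $\beta>\alpha$. For $\beta=\alpha$ they found arbitrarily small smooth data whose solutions either blow up or become large within an arbitrarily short time. They also found data with no odd-odd solution in $\calC^{0,\alpha}$, and the uniqueness theorem of In, Kim, Kim and Lee \cite{IKKL} has since removed this symmetry restriction. These results rest on data whose velocity gradient is large or infinite from the start. They leave open whether a solution starting in a well-posedness class can break down. The known singularities for generalized SQG equations use a boundary \cite{KRYZ,Z}, touching patches \cite{JZ1}, infinite energy \cite{CC}, or, for $1<\alpha<2$, an external force \cite{CDLM}. The last paper records the problem on the plane as open, and explains why its growth mechanism, linear shearing, is too slow for $\alpha\le1$.

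In this work we obtain blow-up for \eqref{eq} in a borderline well-posedness class. Let $\omega_h(r)=\sup_{|x-y|\le r}|h(x)-h(y)|$ and
\[
[h]_\X=\int_0^\infty\frac{\omega_h(r)}{r^{1+\alpha}}\,dr,\qquad \X=\{h\in L^1\cap L^\infty:\ [h]_\X<\infty\}.
\]
This is the space $L^1\cap B^\alpha_{\infty,1}$, and $L^1\cap\calC^{0,\beta}\subset\X\subset L^1\cap\calC^{0,\alpha}$ for every $\beta>\alpha$. The first statement fixes the setting.

\begin{theorem}[Well-posedness in $\X$]\label{thm:wp}
For every $\theta_0\in\X$, equation \eqref{eq} has a unique maximal solution $\theta\in L^\infty_{\rm loc}([0,T^*);\X)$, and $T^*\ge c/[\theta_0]_\X$ with $c=c(\alpha)>0$. Its velocity is Lipschitz, and $\int_0^{T^*}\|\nabla u\|_{L^\infty}\,dt=\infty$ if $T^*<\infty$. The flows of two solutions that are bounded in $\X$ on $[0,T]$ satisfy
\[
\sup_{t\le T}\|\Phi_1(t)-\Phi_2(t)\|_{L^\infty}\le C\|\theta_{1,0}-\theta_{2,0}\|_{L^1\cap L^\infty}.
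\]
\end{theorem}

\begin{remark}
We claim no novelty for the ingredients of Theorem \ref{thm:wp}. The Dini condition appears in the local theory of Jeon and Zlato\v s \cite{JZ2}, and flows are compared through rearrangements in \cite{IKKL}.
\end{remark}

Our main result is that $T^*$ can be finite.

\begin{theorem}[Finite-time blow-up in $\X$]\label{thm:main}
Let $0<\alpha<1$. For any $\e,T>0$ there is a compactly supported $\theta_0\in\X$, smooth away from one point, with $\|\theta_0\|_{\calC^{0,\alpha}}<\e$, such that \eqref{eq} has no solution in $L^\infty(0,T;L^1\cap\calC^{0,\alpha})$. In particular, the solution given by Theorem \ref{thm:wp} blows up at a time $T^*\in(0,T]$.
\end{theorem}

The data of \cite[Theorem 1.2]{CJK} become unbounded in $\X$ as the prescribed amount of norm inflation grows. Theorem \ref{thm:main} shows that this can be avoided.

\begin{corollary}[Norm inflation from a bounded subset of $\X$]\label{cor}
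For any $\e,T>0$ there is a sequence $\theta_0^j\in\calC_c^\infty$, bounded in $\X$ and with $\|\theta_0^j\|_{\calC^{0,\alpha}}<\e$, whose smooth solutions satisfy $\sup_{t<\min\{T,T_j^*\}}\|\theta^j(t)\|_{\calC^{0,\alpha}}\to\infty$.
\end{corollary}

\begin{remark}
We do not obtain blow-up from data in $\calC^{0,\beta}$ with $\beta>\alpha$. Our length scales come from a limiting argument, which gives no rate. The proof is also a dichotomy: either some smooth datum already blows up, or the cascade below can be built, and we do not decide which. The case $\alpha=1$ is not covered, since we use the local integrability of $K$ throughout.
\end{remark}

The proof of Theorem \ref{thm:main} follows one particle and the factor $e^{w(t)}$ by which a material line element through it is stretched. A very small strip placed next to the particle, parallel to the line element, is thinned by $e^{w}$. The shear it induces is then $e^{\alpha w}$ times its contribution to the initial norm. Strong shears along the line element are therefore cheap, but they do not stretch it. We get the missing transversal velocity from the instability of the strip. The ambient strain carries an exponentially small wave on its edges through the band of unstable wave numbers. The wave leaves the band as a neutral wave and, a little later, resonates with the particle. This tilts the line element once, at a time we can prescribe, and the shear of the strip turns the tilt into a lasting change of $\dot w$. Many weak nested strips add a prescribed function to $\dot w$. In this way we drive $w$ to infinity so fast that the strips have summable norms.

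Building a singularity from nested layers, each of which sees the previous ones as a linear flow, is the method of C\'ordoba, Mart\'inez-Zoroa and their collaborators \cite{CMZZ,CM,CDLM}. Placing every layer at time zero and relying on exponential amplification to keep it small is an idea from OpenAI's construction for the three-dimensional Euler equations (see the exposition \cite{Zh}), also used for the porous media equation \cite{Dai}. The linear instability of strips in shear and strain is classical \cite{D,DHJS,HPGS}. Scott and Dritschel \cite{SD} observed a cascade of filament instabilities numerically for SQG, although ours is arranged differently and every wave in it stays small.

\subsubsection*{Notations} We write $p=2-\alpha\in(1,2)$, $x^\perp=(x_2,-x_1)$, and $[h]_\alpha$ for the $\calC^{0,\alpha}$ seminorm. The letters $c,C$ denote positive constants that may change from line to line. The relation $f\ls g$ means $f\le Cg$, and $f\simeq g$ means $f\ls g\ls f$.

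\subsubsection*{Outline of the paper} Section \ref{sec:lip} collects estimates for the velocity. Theorem \ref{thm:wp} is proved in Section \ref{sec:wp}, and Theorem \ref{thm:main} and Corollary \ref{cor} in Section \ref{sec:bu}.

\section{Lipschitz estimates}\label{sec:lip}

\begin{lemma}\label{lem:lip}
Let $h\in\X$, let $\Phi$ be a Lipschitz map of $\R^2$, and let $\Psi$ be a measure-preserving homeomorphism. Then $[h]_\alpha\ls[h]_\X$ and
\begin{gather}
\|K\star h\|_{L^\infty}\ls\|h\|_{L^1\cap L^\infty},\qquad \|\nabla (K\star h)\|_{L^\infty}\ls[h]_\X,\qquad [h\circ\Phi]_\X\le\|\nabla\Phi\|_{L^\infty}^\alpha[h]_\X,\label{lip}\\
\|K\star(h\circ\Psi-h)\|_{L^\infty}\ls[h]_\X\|\Psi-{\rm id}\|_{L^\infty}.\label{rearr}
\end{gather}
If $h$ is bounded and Lipschitz, then
\begin{equation}\label{interp}
[h]_\X\ls\|h\|_{L^\infty}^{1-\alpha}\|\nabla h\|_{L^\infty}^\alpha,\qquad [h]_\X\ls1+\|h\|_{\calC^{0,\alpha}}\log(e+\|\nabla h\|_{L^\infty}).
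\end{equation}
\end{lemma}

\begin{proof}
Since $\omega_h$ is nondecreasing, $\omega_h(r)\le\alpha r^\alpha[h]_\X$. The bounds \eqref{lip} follow from $|K(x)|\ls|x|^{-1-\alpha}$, from
\[
\nabla(K\star h)(x)=\int\nabla K(x-y)(h(y)-h(x))\,dy,
\]
and from $\omega_{h\circ\Phi}(r)\le\omega_h(\|\nabla\Phi\|_{L^\infty}r)$. Let $d=\|\Psi-{\rm id}\|_{L^\infty}$. The function $K(x-\Psi^{-1}y)-K(x-y)$ is integrable in $y$. Its integral over a ball of large radius $R$ is $O(dR^{-\alpha})$, so it has mean zero. Hence
\[
K\star(h\circ\Psi-h)(x)=\int\big(K(x-\Psi^{-1}y)-K(x-y)\big)(h(y)-h(x))\,dy.
\]
The region $|x-y|\ge2d$ contributes $O(d[h]_\X)$, and its complement contributes $O(d^{1-\alpha}\omega_h(2d))$. This gives \eqref{rearr}. For \eqref{interp}, bound $\omega_h(r)$ by the least of $r\|\nabla h\|_{L^\infty}$, $r^\alpha[h]_\alpha$ and $2\|h\|_{L^\infty}$.
\end{proof}

\section{Well-posedness in $\X$}\label{sec:wp}

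Solutions are understood in the sense of distributions. If $\theta\in L^\infty(0,T;L^1\cap\calC^{0,\alpha})$, then $u$ is bounded and log-Lipschitz \cite[Lemma 2.1]{CJK}. A bounded solution of the transport equation with such a divergence-free velocity is carried by its measure-preserving flow \cite{BC,AB}. Thus $\theta(t)=\theta_0\circ\Phi(t)^{-1}$. In particular, $\theta$ is continuous on $[0,T]\times\R^2$ and conserves every $L^q$ norm.

\subsection{Existence, uniqueness and stability}
Let $u^0=0$, let $\Phi^n$ be the flow of $u^n$, and set $\theta^{n+1}=\theta_0\circ(\Phi^n)^{-1}$ and $u^{n+1}=K\star\theta^{n+1}$. By \eqref{lip} and induction, $[\theta^n]_\X\le2[\theta_0]_\X$ for $t\le c/[\theta_0]_\X$. Put $d_n=\|\Phi^n-\Phi^{n-1}\|_{L^\infty}$. Applying \eqref{rearr} with $\Psi=\Phi^{n-1}\circ(\Phi^n)^{-1}$ gives $d_{n+1}(t)\le C\int_0^td_n$. So the flows converge uniformly, and the limit yields a solution.

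For two solutions we write $\theta_1=\theta_2\circ\Phi_2\circ\Phi_1^{-1}+(\theta_{1,0}-\theta_{2,0})\circ\Phi_1^{-1}$. Then \eqref{lip}, \eqref{rearr} and Gr\"onwall's lemma give the stability estimate, and with it uniqueness. Finally, $[\theta(t)]_\X\le[\theta_0]_\X\exp(\alpha\int_0^t\|\nabla u\|_{L^\infty})$ gives the continuation criterion. This proves Theorem \ref{thm:wp}.

\subsection{Smooth solutions}

\begin{lemma}\label{lem:smooth}
Let $\bar\theta$ be the maximal solution with datum $\bar\theta_0\in\calC_c^\infty$.
\begin{enumerate}
\item[(i)] It is smooth on $[0,T^*)$. If $T^*<\infty$, it is unbounded in $\calC^{0,\alpha}$.
\item[(ii)] Let $T<T^*$, and let $\theta\in L^\infty(0,T;L^1\cap\calC^{0,\alpha})$ be a solution with $|\theta_0|\le R\one_{B(0,R)}$. Then on $[0,T]$,
\[
\|\theta-\bar\theta\|_{L^\infty}+\|u-\bar u\|_{L^\infty}\le C(\bar\theta,T,R)\|\theta_0-\bar\theta_0\|_{L^\infty}.
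\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal V(t)=\int_0^t\|\nabla\bar u\|_{L^\infty}$, so that $\|\nabla\bar\theta\|_{L^\infty}\le e^{\mathcal V}\|\nabla\bar\theta_0\|_{L^\infty}$. Smoothness follows by iteration, as convolution with $K$ gains $1-\alpha$ derivatives. If $\bar\theta$ is bounded in $\calC^{0,\alpha}$, then \eqref{interp} gives $\dot{\mathcal V}\ls1+\mathcal V$, so $T^*=\infty$. In (ii) the velocities are bounded, so both supports stay in a fixed ball and $\|u-\bar u\|_{L^\infty}\ls\|\theta-\bar\theta\|_{L^\infty}$. Now integrate $(\pa_t+u\cdot\nabla)(\theta-\bar\theta)=-(u-\bar u)\cdot\nabla\bar\theta$ along the flow of $u$.
\end{proof}

\section{Finite-time blow-up in $\X$}\label{sec:bu}

By the scalings $\lambda^{-\alpha}\theta(t,\lambda x)$ and $\lambda\theta(\lambda t,x)$, it is enough to prove Theorem \ref{thm:main} with $T=1$ and with the smallness condition $[\theta_0]_\alpha\le\e$. If some $\theta_0\in\calC_c^\infty$ with $[\theta_0]_\alpha<\e$ has $T^*\le1$, then Lemma \ref{lem:smooth} shows that this datum will do. We may therefore assume:
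\begin{equation}\label{G}
\text{every $\theta_0\in\calC_c^\infty$ with $[\theta_0]_\alpha<\e$ has $T^*>1$.}\tag{G}
\end{equation}

\subsection{Setup of initial data}

A \emph{background} is a continuous path $M(t)$, $0\le t\le1$, of trace-free $2\times2$ matrices. Its deformation $D$ solves $\dot D=MD$, $D(0)=\mathrm{Id}$. A \emph{layer} over $M$ is a bounded solution of
\begin{equation}\label{layer}
\pa_t\Theta+(Mx+K\star\Theta)\cdot\nabla\Theta=0\quad\text{on }[0,1]\times\R^2,
\end{equation}
uniformly Lipschitz in $x$ and supported in a strip $\{|e\cdot D^{-1}x|\le C\}$, together with a trajectory $Y(t)$ of this velocity outside the support. The convolution converges absolutely because $\alpha>0$. The \emph{size} and the \emph{output} of the layer are
\[
|\Theta|_*=\|\Theta(0)\|_{L^\infty}^{1-\alpha}\|\nabla\Theta(0)\|_{L^\infty}^\alpha\qquad\text{and}\qquad M(t)+\nabla(K\star\Theta)(t,Y(t)).
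\]
A \emph{stack} is a finite sequence of layers, each over the output of the one before. A \emph{marked solution} $(\theta,\xi)$ is a solution of \eqref{eq} on $[0,1]$ with $\theta_0\in\calC_c^\infty$, together with a trajectory $\xi(t)$ outside its support. Its background is $\nabla u(t,\xi(t))$.

The next lemma turns stacks into solutions.

\begin{lemma}\label{lem:nest}
Assume \eqref{G}. There is $C_*=C_*(\alpha)$ with the following property. Let $(\bar\theta,\bar\xi)$ be a marked solution with $[\bar\theta_0]_\alpha<\e$, let $\Theta_1,\dots,\Theta_m$ be a stack over its background with $C_*|\Theta_i|_*<\e$ for all $i$, and let $\eta>0$. Then there is a marked solution $(\theta,\xi)$ whose background is uniformly within $\eta$ of the output of the stack, such that
\[
[\theta_0]_\alpha<\e,\qquad[\theta_0-\bar\theta_0]_\X\le C_*\sum_i|\Theta_i|_*,\qquad\|\theta_0-\bar\theta_0\|_{L^\infty}\le\eta,\qquad[\theta(1)]_\alpha\ge\tfrac12[\Theta_m(1)]_\alpha,
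\]
and $B(\bar\xi(0),\eta)$ contains $\xi(0)$ and $\supp(\theta_0-\bar\theta_0)$.
\end{lemma}

\begin{proof}
We treat one layer $(\Theta,Y)$ over $M$, assuming only that the background $\bar M$ of $(\bar\theta,\bar\xi)$ is within $\eta'\le1$ of $M$, where $\eta'$ depends only on the layer and on $\eta$. The general case follows by choosing the tolerances from the last layer to the first.

Let $\Theta_0^R$ be $\Theta(0)$, cut off smoothly at distance $R$ and mollified at scale $1/R$. Put
\[
\theta_0=\bar\theta_0+h,\qquad h(x)=\lambda^{-\alpha}\Theta_0^R(\lambda(x-\bar\xi(0))).
\]
We choose $R$ large, then $\eta'$ small, then $\lambda$ large. By \eqref{interp}, both $[h]_\alpha$ and $[h]_\X$ are at most $C_*|\Theta|_*$. Considering distances below and above $\lambda^{-1/2}$ separately, we get $[\theta_0]_\alpha\le\max\{[\bar\theta_0]_\alpha,[h]_\alpha\}+o(1)<\e$ as $\lambda\to\infty$. So $\theta$ exists on $[0,1]$ by \eqref{G}.

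\emph{Step 1: the outer part.} Write $\theta=\theta^o+\theta^i$, where $\theta^o$ and $\theta^i$ are the transports of $\bar\theta_0$ and $h$ by $u$. As $\lambda\to\infty$, Lemma \ref{lem:smooth}(ii) shows that $\theta^o\to\bar\theta$ and $u\to\bar u$ uniformly, so the flows converge too. Hence, on a ball of fixed radius around $\bar\xi(t)$, the function $\theta^o$ vanishes and $u^o=K\star\theta^o$ tends to $\bar u$ in $\calC^2$. Let $\xi^o$ be the trajectory of $u^o$ starting at $\bar\xi(0)$. Then $\Theta^\lambda(t,x)=\lambda^\alpha\theta^i(t,\xi^o+x/\lambda)$ has datum $\Theta_0^R$ and is transported by $K\star\Theta^\lambda+u^\lambda$, where
\[
u^\lambda(t,x)=\lambda\big(u^o(t,\xi^o+x/\lambda)-u^o(t,\xi^o)\big)\longrightarrow\bar M(t)x\quad\text{in }\calC^1_{\rm loc},\text{ uniformly in $t$}.
\]
By conservation of $L^q$ norms, $|K\star\Theta^\lambda|\le C_R$. So, for large $\lambda$, the support of $\Theta^\lambda$ stays in a ball that depends only on $R$ and the layer. We enlarge this ball to contain a unit neighborhood of the path $Y$.

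\emph{Step 2: the inner part.} Pass to the variable $y=D^{-1}x$, and let $K_t=D^{-1}K(D\,\cdot)$. Then $\Theta$ is transported by $K_t\star\Theta$, and $\Theta^\lambda$ by $K_t\star\Theta^\lambda+E$. After cutting $E$ off outside the ball, we have $|E|\le1/R$ everywhere if $\eta'$ is small and $\lambda$ is large.

If $|g|\le1$ and $g$ is supported in a strip of width $\ell$, then $|K_t\star g|\ls\ell^{1-\alpha}$. Therefore $\Theta^\lambda$ stays in a fixed strip, and its velocity is bounded, with bounds independent of $R$ and $\lambda$. On a fixed strip, $|g|\le\langle y\rangle^{\alpha/2}$ implies $|K_t\star g|\ls\langle y\rangle^{\alpha/2}$. The difference $g=\Theta^\lambda-\Theta$ solves
\[
\pa_tg+(K_t\star\Theta^\lambda+E)\cdot\nabla g=-(K_t\star g+E)\cdot\nabla\Theta,\qquad|g(0,y)|\ls R^{-\alpha/2}\langle y\rangle^{\alpha/2}.
\]
The weight changes by a bounded factor along characteristics, so Gr\"onwall's lemma gives $|g|\ls R^{-\alpha/2}\langle y\rangle^{\alpha/2}$ on $[0,1]$.

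Thus the scalars, the velocities and the flows converge locally uniformly as $R\to\infty$. The trajectory $Y^\lambda$ starting at $Y(0)$ is close to $Y$ and stays at a fixed distance from $\supp\Theta^\lambda$. It follows that, back in the variable $x$, the matrix $\nabla(K\star\Theta^\lambda)(Y^\lambda)$ is close to $\nabla(K\star\Theta)(Y)$. We take $\xi=\xi^o+Y^\lambda/\lambda$. The bound for $[\theta(1)]_\alpha$ follows by evaluating at two points where $\Theta(1)$ almost attains its seminorm.
\end{proof}

\subsubsection*{Plane layers}
For $0<d\le\frac12$, let $f=f_d$ be $\one_{[-1,1]}$ mollified at scale $d$ with a fixed even nonnegative mollifier. Then $f'=-J\varrho$, where $J=\operatorname{sgn}y$ and $\varrho$ is the sum of two probability densities, supported on the \emph{fronts} $|y\mp1|\le d$. Integrating $K$ in $x_1$ shows that the velocity of $f(x_2)$ is $(U_d(x_2),0)$, where
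\[
U_d=-c_0|\cdot|^{1-\alpha}\star f',\qquad c_0>0.
\]
In particular, $U_d'>0$ on $(1+d,\infty)$. Take $d=\frac12$. Every multiple of $f(e\cdot D^{-1}x)$ solves \eqref{layer}, and we mark a point of the line $e\cdot D^{-1}x=2$. For each $\gamma\in\R$ this gives a \emph{plane layer} of size $\ls|\gamma||e|^\alpha$, with output $M+\gamma|k|^{-p}k^\perp\otimes k$, where $k=D^{-T}e$. Since $k^\perp=De^\perp$, the new deformation is
\begin{equation}\label{plane}
D(t)\Big(\mathrm{Id}+\gamma\,e^\perp\otimes e\int_0^t|D^{-T}e|^{-p}\,dt'\Big).
\end{equation}

\subsubsection*{Strain and shear}
Write $De_1=e^{w}\mathcal Re_1$, where $\mathcal R(t)$ is a rotation. Since $K$ commutes with rotations, \eqref{layer} keeps its form in the frame rotating with $\mathcal R$, with $M$ replaced by
\[
\begin{pmatrix}\dot w&b\\0&-\dot w\end{pmatrix}.
\]
Here $(\dot w,b/2)$ is the first row of the symmetric part of $\mathcal R^TM\mathcal R$, and it depends continuously on $M$. We describe backgrounds by the pair $(w,b)$. A plane layer with $e=e_2$ is called \emph{aligned}. It leaves $w$ and $\mathcal R$ unchanged and adds $\gamma e^{\alpha w}$ to $b$. It also satisfies $[\Theta(1)]_\alpha\simeq|\gamma|e^{\alpha w(1)}$.

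\begin{lemma}\label{lem:start}
For any $B\ge1$ and $\eta>0$ there is a stack over $M=0$, all of whose layers have size at most $\eta$, with output satisfying $\big|\dot w-\frac2p\frac B{1+Bt}\big|+|b|\le\eta$.
\end{lemma}

\begin{proof}
Alternate plane layers with $e=e_\pm=(\pm\nu,1)$ and $\gamma=\pm\rho/(2\nu)$. By \eqref{plane}, a pair of them is one step of length $\rho$ of a consistent scheme for
\[
\pa_sD=\frac D{2\nu}\sum_\pm\pm\,e_\pm^\perp\otimes e_\pm\int_0^t|D^{-T}e_\pm|^{-p}\,dt',\qquad D|_{s=0}=\mathrm{Id}.
\]
This is an ordinary differential equation with smooth right-hand side on the invertible paths in $\calC^1([0,1];\R^{2\times2})$, so the scheme converges as $\rho\to0$. Since $e_+^\perp\otimes e_+-e_-^\perp\otimes e_-=2\nu\operatorname{diag}(1,-1)$, the solution is $\operatorname{diag}(e^w,e^{-w})$, where
\[
\pa_s\pa_tw=(e^{2w}+\nu^2e^{-2w})^{-p/2},\qquad w|_{s=0}=w|_{t=0}=0.
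\]
For $\nu=0$ this is solved by $w=\frac2p\log(1+pst/2)$. Stop at $s=2B/p$, and take first $\nu$ and then $\rho$ small.
\end{proof}

\subsection{Velocity approximation for an unstable strip}

Let $L\ge6$, $A\ge1$, $0<\delta\le1$ and $I=[t_I,1]\subset[0,1]$. We call $(w,b)$ \emph{$L$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $L^{-1}\le\dot w\le Le^{A^{1/20}}$ on $[0,1]$, and $w(1)+\log(1/\delta)\le LA^{1/20}$.
\item[(A2)] $|I|\le L\delta$, $\ L^{-1}\le\delta\dot w\le L$ on $I$, and $w(1)-w(t_I)\ge\frac13+\frac1L$.
\item[(A3)] $b=b_1+b_2$ with $b_1\in\calC^1$, and on $[0,1]$
\[
\delta|b_1|+\delta^2|\dot b_1|+\delta\int_0^1|\dot b_1|\le LA^{6/7},\qquad\delta|b_2|+\int_0^1|b_2|\le L.
\]
\end{enumerate}
In this subsection $A$ is large and $o(1)$ refers to $A\to\infty$. All constants, including those in exponents, depend only on $\alpha$ and $L$. The key result says that three layers can add a small step to $\dot w$ at a prescribed time $s$.

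\begin{proposition}\label{prop}
There is $N\ge2$, and for each large $A$ a number $S\simeq1$, with the following property. Let $(w,b)$ be $L$-admissible, let $s\in I$ satisfy $w(1)-w(s)\le\frac1{10}$, and let $\eta\in\R$ satisfy $|\eta|\le A^{-N}$. Let $a\in\R$ and $r=ae^{\alpha w}$, with $\frac12\le\delta|r(1)|/A\le2$. Then there is a stack of three layers, of sizes at most $A^N|a|$, whose output $(w+\tilde w,b+\tilde b)$ satisfies
\begin{equation}\label{ramp}
\Big|\dot{\tilde w}-\frac\eta\delta\,\frac{F(t)}{F(s)}\one_{t>s}\Big|+\big|\tilde b+\alpha Sr\tilde w\big|\le\frac{C|\eta|}\delta\,\E_s(t)
\end{equation}
on $[0,1]$, where
\[
F=(b_1+Sr)e^{-2w},\qquad\E_s(t)=A^{-1/6}\one_I(t)+\one_{|t-s|\le\delta A^{-1/3}}+e^{-\sqrt A}.
\]
The last layer satisfies $[\Theta(1)]_\alpha\ge cA$.
\end{proposition}

The symmetry $\Theta(x)\mapsto-\Theta(-x_1,x_2)$ changes the signs of $a$ and $b$, so we assume $a>0$.

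\subsubsection{The strip}
Let
\[
G_\mu(y)=\frac1{2\pi}\int_\R e^{ily}(l^2+\mu^2)^{-p/2}\,dl=\mu^{\alpha-1}G_1(\mu y).
\]
The Bessel kernel $G_1$ is even, positive, decreasing on $[0,\infty)$, of class $\calC^{0,1-\alpha}$, and smooth away from $0$. Both $G_1$ and $G_1'$ are $O(e^{-|y|/2})$ for $|y|\ge1$. Put
\[
\Gamma(\mu)=G_\mu(0)-G_{\mu_0}(0),\qquad g(\mu)=G_\mu(2),\qquad\mu=\mu_0e^{-2v}.
\]
We fix $\mu_0=\mu_0(\alpha)$ so large that $b_0:=c_02^{1-\alpha}-G_{\mu_0}(0)>0$ and, for all $v\le\frac14$,
\begin{equation}\label{mu0}
|g'|\le\tfrac12|\Gamma'|,\qquad\text{and}\qquad g\le G_\mu(1)\le\tfrac12|\Gamma|\ \text{ if }|v|\ge\tfrac1{20}.
\end{equation}
Let $d=A^{-N_1}$, where $N_1$ will be fixed in Lemma \ref{lem:lin}, and let $U=U_d+b_0y$. As $d\to0$, $U$ tends to
\[
U^0=c_0(|y-1|^{1-\alpha}-|y+1|^{1-\alpha})+b_0y,
\]
and $U=-G_{\mu_0}(0)J+O(d^{1-\alpha})$ on the fronts. The function $U^0$ increases on $[1,\infty)$ from a negative value to $+\infty$. Let $y_*>1$ be the point where it equals the value of $\sqrt{\Gamma^2-g^2}$ at $v=\frac1{10}$, and set $S=U'(y_*)\simeq1$.

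The first layer of the stack is aligned, with $\gamma=ab_0$. For the second we work in the rotating frame and set
\[
y=(ke^{-w}x_1,\,e^wx_2),\qquad\mu=ke^{-2w},\qquad\sigma=b/r,\qquad\sigma_i=b_i/r,
\]
with a constant $k>0$. We look for $\Theta=af(y_2-\zeta(t,y))$, where $\zeta$ is $2\pi$-periodic in $y_1$. A change of variables shows that \eqref{layer} holds if
\begin{equation}\label{zeta}
\begin{gathered}
\pa_t\zeta+\mu r\big[(U+\sigma y_2)e_1+\nabla^\perp\psi\big]\cdot\nabla\zeta=-\mu r\,\pa_1\psi,\\
\psi=(-\mu^2\pa_1^2-\pa_2^2)^{-p/2}\omega,\qquad\omega=f(y_2-\zeta)-f(y_2).
\end{gathered}
\end{equation}

On $I$ we have $r\simeq A/\delta$, $|\sigma_1|+\delta|\dot\sigma_1|\ls A^{-1/7}$ and $|\sigma_2|\ls1/A$. Define
\[
\Omega=\sqrt{(\Gamma+\sigma_1)^2-g^2},\qquad c_*=U(y_*)+\sigma_1y_*.
\]
By the intermediate value theorem we can choose $k$ so that
\begin{equation}\label{res}
v(s)=\tfrac1{10}+o(1)\qquad\text{and}\qquad\Omega=c_*\ \text{ at }t=s.
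\end{equation}
As $v-w$ is constant, $v(1)<\frac14$, and $v(t_0)=-\frac1{10}$ for some $t_0\in I$. On $[t_0,1]$ we use the time $\tau=A^{-1}\int_{t_0}^t\mu r\,dt'$, with derivatives denoted by primes. Then $d\tau/dt\simeq1/\delta$, $v'\simeq1$ and $\sigma_1'=o(1)$. We write $\tau_s=\tau(s)$.

\subsubsection{The two-front system}
Linearizing \eqref{zeta} amounts to dropping $\nabla^\perp\psi\cdot\nabla\zeta$ and replacing $\omega$ by $J\varrho\zeta$. The mode $\zeta_j(y_2)e^{ijy_1}$ then obeys
\begin{equation}\label{lin}
\pa_t\zeta_j=-ij\mu r\,(U+\sigma y_2+\calK_{|j|\mu}J)\zeta_j,\qquad\calK_\nu h=G_\nu\star(\varrho h),
\end{equation}
and $\zeta_0$ is constant in time. This is a closed system on the fronts, and $\calK_\nu$ is self-adjoint on $L^2(\varrho\,dy_2)$. For $j=1$, $d=0$ and values $z_\pm$ on the two fronts, it becomes
\begin{equation}\label{two}
\begin{pmatrix}z_+\\z_-\end{pmatrix}'=-iA\begin{pmatrix}\Gamma+\sigma&-g\\g&-\Gamma-\sigma\end{pmatrix}\begin{pmatrix}z_+\\z_-\end{pmatrix}.
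\end{equation}
For this system only, we continue the coefficients past $t=1$ until $v=\frac14$, with $v$ affine in $\tau$, $\sigma_1$ constant and $\sigma_2=0$. The phase of an unperturbed particle at height $y_*$, and the effect of the wave on it, are
\[
\phi=A\int_0^\tau(U(y_*)+\sigma y_*),\qquad Z=A\int_0^\tau\hat\psi(y_*)e^{i\phi},\qquad\text{where}\quad\hat\psi(y_2)=G_\mu(y_2-1)z_+-G_\mu(y_2+1)z_-.
\]

\begin{lemma}\label{lem:two}
There is a nondecreasing function $0<W\le1$, with $W(0)\le e^{-cA}$, such that the propagator of \eqref{two} from $\tau_a$ to $\tau_b\ge\tau_a$ has norm at most $A^CW(\tau_b)/W(\tau_a)$. Moreover, \eqref{two} has a solution with $|z|\le A^CW$ and $|z|\le CA^{1/3}$ for which, on $[t_0,1]$,
\begin{equation}\label{Z}
|Z-Z_\infty\one_{t>s}|\le CA^{1/2}\E_s,\qquad\text{with a constant }Z_\infty\in\mathbb C,\quad|Z_\infty|\simeq A^{1/2}.
\end{equation}
\end{lemma}

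\begin{proof}
Put $q=(z_++z_-,\,-i(z_+-z_-))$, $\lambda_1=g+\Gamma+\sigma_1$ and $\lambda_2=g-\Gamma-\sigma_1$. Then
\[
q_1'=(A\lambda_1+\rho)q_2,\qquad q_2'=(A\lambda_2-\rho)q_1,\qquad\rho=A\sigma_2=O(1).
\]
This system is real, so it suffices to consider real $q$. By \eqref{mu0}, $\lambda_1'\simeq1$ and $-\lambda_2'\simeq1$, and $\lambda_1,\lambda_2$ vanish at times $\tau_1,\tau_2$ at which $|v|<\frac1{20}$. Since $\lambda_1+\lambda_2=2g\simeq1$, we have $\tau_2-\tau_1\simeq1$. Also $\tau_s-\tau_2\simeq1$.

\emph{Step 1: the unstable band.} On $\mathcal J=[\tau_1+C/A,\tau_2-C/A]$ both coefficients lie in $[0,CA]$, so the propagator has nonnegative entries. Let $q$ be the solution equal to $(1,1)$ at the left end of $\mathcal J$. Its components are nondecreasing on $\mathcal J$, and $q_1+q_2$ grows by a factor $e^{cA}$ on the middle third. The derivatives of $q_1/q_2$ and $q_2/q_1$ are at most $CA$, so $\min_iq_i\ge c|q|/A$. By positivity, the propagator within $\mathcal J$ has norm at most $CA|q(\tau_b)|/|q(\tau_a)|$. We let $W=|q|/\max_{\mathcal J}|q|$ on $\mathcal J$, and extend it by constants.

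\emph{Step 2: outside the band.} For $\tau>\tau_2$, the energy $E=|\lambda_1|q_2^2+|\lambda_2|q_1^2$ of any solution satisfies
\[
E'=\lambda_1'q_2^2-\lambda_2'q_1^2-4\rho g\,q_1q_2.
\]
Hence
\begin{equation}\label{energy}
-C(\tau-\tau_2)^{-1/2}E\le E'\le C(\tau-\tau_2)^{-1}E.
\end{equation}
Similarly, $|E'|\le CE/(\tau_1-\tau)$ for $\tau<\tau_1$. We use these inequalities at distance at least $1/A$ from $\tau_1$ and $\tau_2$, and Gr\"onwall's lemma on the remaining intervals of length $O(1/A)$. It follows that on each side of $\mathcal J$ the propagator and its inverse are bounded by $A^C$. This proves the first assertion.

Normalize the solution of Step 1 by $|q(\tau_s)|=1$. By \eqref{energy}, $E\le C$ for all $\tau>\tau_2$. There we get $|q_2|\le C$, $|q_1|\le C(\tau-\tau_2)^{-1/2}$ and $|q_1'|\le CA$. Using the second bound for $\tau-\tau_2\ge A^{-2/3}$ and the third before that, we obtain $|q|\le CA^{1/3}$. By monotonicity this also holds on $\mathcal J$. The bound $|z|\le A^CW$ follows, and so $z$ is exponentially small before $\mathcal J$.

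\emph{Step 3: the nonresonant part of $Z$.} The interval $[0,\tau_1]$ contributes $O(1)$. Let $\mathcal M$ be the matrix in \eqref{two} with $\sigma_1$ in place of $\sigma$. Its eigenvalues are $\pm\Omega$, and $\Omega^2=-\lambda_1\lambda_2$. The vector $\tilde z=e^{i\phi}z$ solves
\[
\tilde z'=-iA(\mathcal M-c_*)\tilde z+O(|z|).
\]
Let $\tau_3=(\tau_2+\tau_s)/2$. We have $\Omega^2\le0$ on $[\tau_1,\tau_2]$, and $(\Omega^2)'\simeq1$ after $\tau_2$. By \eqref{res}, $\mathcal M-c_*$ therefore has a bounded, Lipschitz inverse on $[\tau_1,\tau_3]$. Solving the equation for $A\tilde z$ and integrating by parts gives $|Z|\le CA^{1/3}$ up to time $\tau_3$.

For $\tau\ge\tau_3$, the eigenvectors of $\mathcal M$ are $(1,\varkappa)$ and $(\varkappa,1)$, where $\varkappa=g/(\Gamma+\sigma_1+\Omega)$ is Lipschitz and lies in $(0,1-c)$. Write
\[
\tilde z=h_+e^{-iA\Phi}(1,\varkappa)+h_-e^{iA\int_{\tau_s}^\tau(\Omega+c_*)}(\varkappa,1),\qquad\Phi=\int_{\tau_s}^\tau(\Omega-c_*).
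\]
Then $|h_\pm|+|h_\pm'|\le C$. As $q$ is real, $|z_+|=|z_-|$. This gives $|h_+|=|h_-|$, and both are $\simeq1$ at $\tau_s$. The $h_-$ term contributes $O(1)$ to $Z$, by integration by parts. What remains is
\[
A\int_{\tau_3}^\tau he^{-iA\Phi},\qquad h=h_+\big(G_\mu(y_*-1)-\varkappa G_\mu(y_*+1)\big).
\]
Here $h$ is Lipschitz, $|h(\tau_s)|\simeq1$, $\Phi(\tau_s)=\Phi'(\tau_s)=0$ and $\Phi''\simeq1$.

\emph{Step 4: the resonance.} Integrating by parts on $|\tau-\tau_s|\ge1/A$, we may replace $h$ by $h(\tau_s)$ at a cost $O(\log A)$. Let $\mathcal I(\tau)=\int_{\tau_3}^\tau e^{-iA\Phi}$, and let $\mathcal I_\infty$ be its value at the end of the extended interval. Van der Corput's lemma gives
\[
|\mathcal I-\mathcal I_\infty\one_{\tau>\tau_s}|\le C\min\{A^{-1/2},(A|\tau-\tau_s|)^{-1}\},\qquad|\mathcal I_\infty|\le CA^{-1/2}.
\]
For the lower bound, substitute $x=A\Phi$ on each side of $\tau_s$. Each side contributes $\int_0^\infty\chi(x)\sin x\,dx$ to $-\im\mathcal I_\infty$. The function $\chi=1/(A|\Phi'|)$, extended by zero, is nonincreasing, and $\chi\simeq(Ax)^{-1/2}$ for $x\le cA$. The integral is thus at least $\int_0^\pi(\chi(x)-\chi(x+\pi))\sin x\,dx$. Its integrand is nonnegative, and small $x$ alone contribute $cA^{-1/2}$. So \eqref{Z} holds with $Z_\infty=Ah(\tau_s)\mathcal I_\infty$.
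\end{proof}

\subsubsection{The linearized strip}
Let $\calH=L^2(\mathbb T\times\R;\varrho(y_2)\,dy)$. From now on we regard $W$ and $z$ as functions of $t$.

\begin{lemma}\label{lem:lin}
If $N_1$ is large, the propagator of \eqref{lin} on $\calH$ is bounded by $C$ between any two times in $[0,t_0]$, and by $A^CW(t)/W(t')$ for $t_0\le t'\le t\le1$. The solution equal to $z_\pm(t_0)e^{iy_1}$ on the fronts at time $t_0$ stays within $A^{-2}W$ of $z_\pm e^{iy_1}$ on $[t_0,1]$.
\end{lemma}

\begin{proof}
By conjugation we may take $j\ge1$. First let $j\ge2$, or let $j=1$ and $t\le t_0$. Then $\nu=j\mu$ is decreasing in $t$, and $\nu\ge\mu_0e^{1/10}$, because $2e^{-1/2}>e^{1/10}$. The function $h=J\zeta_j$ solves
\[
\pa_th=-i\nu r(U+\sigma y_2+J\calK_\nu)h.
\]
Only the interaction between different fronts changes $\|h\|$, so $|\frac d{dt}\log\|h\||\ls\nu rG_\nu(1)$. By (A1), this is at most $1$ as long as $\nu\ge A^{1/10}$.

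Once $\nu\le A^{1/10}$, we have $e^{w(1)-w}\ls A^{1/20}$, and thus $r\ge cA^{19/20}/\delta$. By (A3) and the monotonicity of $r$, the supremum and the total variation of $\sigma_1$ over these times are $o(1)$. Let $\mathcal L=-J(U+\sigma_1y_2)-\calK_\nu$. Since $\|\calK_\nu\|\le G_\nu(0)+G_\nu(1)$, \eqref{mu0} gives $c\le\mathcal L\le C$. The equation reads
\[
\pa_th=i\nu rJ\mathcal Lh-i\nu b_2y_2h,
\]
and its first term conserves $\langle\mathcal Lh,h\rangle$. Bounding the kernels pointwise gives $\|\pa_\nu\calK_\nu\|\ls\nu^{-p}$ and $\nu\|[y_2,\calK_\nu]\|\ls1$. Therefore
\[
\Big|\frac d{dt}\log\langle\mathcal Lh,h\rangle\Big|\ls|\dot\nu|\nu^{-p}+|\dot\sigma_1|+|b_2|.
\]
The right-hand side has bounded integral, uniformly in $j$. This settles these modes.

Now let $j=1$ and $t\ge t_0$. Split $L^2(\varrho\,dy_2)$ into the functions that are constant on each front and their orthogonal complement. In the time $\tau$, the generator differs by $O(Ad^{1-\alpha})$ from the direct sum of \eqref{two} and a skew-adjoint multiplication operator. The claims follow from Lemma \ref{lem:two} and Duhamel's formula, once $Ad^{1-\alpha}$ is a sufficiently large negative power of $A$.
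\end{proof}

\subsubsection{The nonlinear strip}
Let $\eta'\in\mathbb C$, and let $\chi$ be a smooth cutoff equal to $1$ near $0$ and supported in $(-1,1)$. We prescribe
\[
\zeta(t_0,y)=\re\sum_\pm\eta'z_\pm(t_0)\chi(y_2\mp1)e^{iy_1}.
\]

\begin{lemma}\label{lem:nl}
If $N$ is large and $|\eta'|\le A^{-N}$, then \eqref{zeta} has a solution on $[0,1]$ with this value at $t_0$. It satisfies $\|\zeta\|_{H^3}\le|\eta'|e^{-cA}$ on $[0,t_0]$, while on $[t_0,1]$
\[
\|\zeta\|_{H^3}\le A^C|\eta'|,\qquad\|\zeta-\re(\eta'z_\pm e^{iy_1})\|_\calH\le2A^{-2}|\eta'|.
\]
\end{lemma}

\begin{proof}
We use the time $\tau$ on $[t_0,1]$ and the time $t$ on $[0,t_0]$, so both intervals have bounded length. Let $P\ge A$ bound $\mu$, $1/\mu$, $\|f\|_{\calC^5}$, the coefficient of $\nabla^\perp\psi$ in \eqref{zeta}, and the first three $y_2$-derivatives of the shear velocity there. We can take $P=A^C$ on $[t_0,1]$ and $P=e^{CA^{1/20}}$ on $[0,t_0]$.

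While $\|\zeta\|_{H^3}\le1$, the function $\omega$ is supported in a fixed strip, and
\begin{equation}\label{psi}
\|\nabla\psi\|_{L^\infty}+\|\nabla^2\psi\|_{H^2}\le P^C\|\zeta\|_{H^3},\qquad\|\omega+f'\zeta\|_{H^3}\le P^C\|\zeta\|_{H^3}^2.
\end{equation}
Also, $\omega\mapsto\pa_1\psi$ maps $H^{2+\alpha}$ to $H^3$ with norm at most $P^C$. Thus \eqref{zeta} is a transport equation with a source of lower order, and the usual iteration solves it locally in $H^3$. Define
\[
\|\zeta\|_P^2=\sum_{l+m\le3}\|\pa_1^l(P^{-1}\pa_2)^m\zeta\|_{L^2}^2.
\]
In this norm the commutators with the shear velocity are bounded by $C\|\zeta\|_P$. By interpolation, the linear part of the source is bounded by $P^C\|f'\zeta\|_{H^{2+\alpha}}\le\|\zeta\|_P+P^{C'}\|\zeta\|_\calH$. So the time derivative of $\|\zeta\|_P$ is bounded in absolute value by
\begin{equation}\label{high}
C\|\zeta\|_P+P^C\|\zeta\|_\calH+P^C\|\zeta\|_P^2.
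\end{equation}
By \eqref{psi}, $\zeta$ also solves \eqref{lin} with a source of norm at most $P^C\|\zeta\|_P^2$ in $\calH$.

Suppose that $\|\zeta\|_P\le P^{C_1}|\eta'|W$ on $[t_0,t]$. By Lemma \ref{lem:lin} and Duhamel's formula, $\zeta$ is within $P^{C+2C_1}|\eta'|^2W$ of the linear solution in $\calH$. For large $N$ this is at most $A^{-2}|\eta'|W$, so $\|\zeta\|_\calH\le P^C|\eta'|W$ with $C$ independent of $C_1$. As $W$ is nondecreasing, \eqref{high} now gives $\|\zeta\|_P\le P^C|\eta'|W$. Choosing $C_1$ larger than this $C$, and then $N$, closes the bootstrap.

On $[0,t_0]$ we run the same argument backward in time, with the constant $W(t_0)\le e^{-cA}$ in place of $W$. This constant is smaller than any fixed negative power of $P$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop}}
Define $\kappa\simeq1/A$ by requiring $\kappa\mu(b_1+Sr)=1/\delta$ at $t=s$. Apply Lemma \ref{lem:nl} with $\eta'=\eta\kappa/Z_\infty$, so that $|\eta'|\simeq|\eta|A^{-3/2}$. We mark the trajectory $y(t)$ through $(0,y_*)$ at time $t_0$, which lies outside the support. Since $k\le e^{CA^{1/20}}$, we have $k\|\nabla\zeta(0)\|_{L^\infty}\le1$. The layer therefore has size at most $Cad^{-\alpha}\le A^Na$, after increasing $N$.

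In the old rotating frame, the velocity gradient at the marked point is
\[
\begin{pmatrix}\dot w+m_{11}&b+Sr+m_{12}\\m_{21}&-\dot w-m_{11}\end{pmatrix},\qquad
\begin{aligned}
m_{11}&=\mu r\,\pa_1\pa_2\psi,\qquad m_{21}=-\mu^2r\,\pa_1^2\psi,\\
m_{12}&=r\big(\pa_2^2\psi+U'(y_2)-S\big).
\end{aligned}
\]
The angle $\vartheta$ from the old material line to the new one solves
\begin{equation}\label{angle}
\dot\vartheta=m_{21}\cos^2\vartheta-(\dot w+m_{11})\sin2\vartheta-(b+Sr+m_{12})\sin^2\vartheta,\qquad\vartheta(0)=0.
\end{equation}
On $[0,t_0]$, Lemma \ref{lem:nl} and \eqref{psi} show that $y_2-y_*$, the $m_{ij}$ and $\vartheta$ are all $O(|\eta|e^{-cA})$.

Consider $[t_0,1]$. Points near the line $y_2=y_*$ are at a fixed distance from $\supp\omega$, so the derivatives of $\psi$ there are controlled by $\|\omega\|_{L^1}$. By Lemma \ref{lem:nl}, the derivatives of $\psi$ of orders one to three agree with those of $\re(\eta'\hat\psi e^{iy_1})$ up to $O(A^{-2}|\eta'|)$. The trajectory solves
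\[
y_1'=A(U+\sigma y_2+\pa_2\psi),\qquad y_2'=-A\pa_1\psi.
\]
We get first $|y_1-\phi|+|y_2-y_*|\le A^C|\eta'|$, and then $y_2-y_*=\im(\eta'Z)+O(|\eta'|)$. Since $\eta'Z_\infty$ is real, \eqref{Z} gives $|y_2-y_*|\le C|\eta|A^{-1}\E_s$. Together with $|z|\le CA^{1/3}$, this yields
\[
|m_{ij}|\le C|\eta|\delta^{-1}\E_s.
\]
Because $\dot\mu=-2\dot w\mu$, equation \eqref{angle} gives $\frac d{dt}(\vartheta/\mu)=m_{21}/\mu+O(A^C\eta^2/\delta)$. Hence
\[
\vartheta=\mu\re(\eta'Z)+O(|\eta'|)=\eta\kappa\mu\big(\one_{t>s}+O(\E_s)\big).
\]

Rotating the symmetric part of the gradient by $\vartheta$, we find that the new strain and shear are
\begin{align*}
&(\dot w+m_{11})\cos2\vartheta+\tfrac12(b+Sr+m_{12}+m_{21})\sin2\vartheta=\dot w+(b_1+Sr)\vartheta+O(|\eta|\delta^{-1}\E_s),\\
&(b+Sr+m_{12}+m_{21})\cos2\vartheta-2(\dot w+m_{11})\sin2\vartheta=b+Sr+O(|\eta|\delta^{-1}\E_s),
\end{align*}
on all of $[0,1]$. As $\kappa\mu(b_1+Sr)=F(t)/(\delta F(s))$, the first line is the bound for $\dot{\tilde w}$ in \eqref{ramp}. It implies $|\tilde w|\le C|\eta|$ on $I$, and $\tilde w=O(|\eta|e^{-cA})$ before $t_0$.

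The third layer is aligned with the new material line and has $\gamma=-aS$. It subtracts $Sre^{\alpha\tilde w}$ from the shear, which gives the bound for $\tilde b$. It also satisfies $[\Theta(1)]_\alpha\simeq A/\delta$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We first superpose steps to add a given function to $\dot w$. Strips of both signs are used, so that the terms $\alpha Sr\tilde w$ in \eqref{ramp} nearly cancel.

\begin{lemma}\label{lem:block}
Let $N$ be given by Proposition \ref{prop} for $2L$, let $A$ be large, and let $m=\lceil A^N\rceil$. Let $(w,b)$ be $L$-admissible, and let $s_0\in I$ satisfy $s_0<1$ and $w(1)-w(s_0)\le\frac1{12}$. Let $V\in\calC^1([0,1])$ vanish on $[0,s_0]$, with $\delta|V|+\delta^2|\dot V|\le L$. Then there is a stack of $6\lceil A\rceil$ layers, of sizes at most $A^{N+1}\delta^{-1}e^{-\alpha w(1)}$, whose output $(w+\tilde w,b+\tilde b_1+\tilde b_2)$ satisfies
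\[
\Big|\dot{\tilde w}-\frac Vm\Big|+|\tilde b_2|+\frac{|\tilde b_1|+\delta|\dot{\tilde b}_1|}A\le\frac Cm\,\E,\qquad\E=\delta^{-1}\big(A^{-1/6}\one_I+e^{-A^{1/3}}\big).
\]
The last layer satisfies $[\Theta(1)]_\alpha\ge cA$.
\end{lemma}

\begin{proof}
Let $a=A\delta^{-1}e^{-\alpha w(1)}$, $r=ae^{\alpha w}$ and $F^\pm=(b_1\pm Sr)e^{-2w}$. On $I$ we have $\delta|\dot F^\pm|\ls|F^\pm|$. Divide $[s_0,1]$ into $\lceil A\rceil$ equal parts by points $s_i$, and put
\[
\eta_i^\pm=\frac\delta{2m}F^\pm(s_i)\Big(\frac V{F^\pm}(s_i)-\frac V{F^\pm}(s_{i-1})\Big),\qquad\text{so that}\qquad|\eta_i^\pm|\ls\frac{s_i-s_{i-1}}{m\delta}\ls\frac1{mA}.
\]
Apply Proposition \ref{prop} successively with $(a,s_i,\eta_i^+)$ for all $i$, and then with $(-a,s_i,\eta_i^-)$ for all $i$. We keep $b_1$ fixed during this process and put all changes of $b$ into $b_2$. By \eqref{ramp}, the accumulated changes of $\dot w$ and $b$ are $O(A/(m\delta))$ on $I$ and $O(e^{-A^{1/3}})$ elsewhere, and that of $w$ is $O(1/m)$. So the background remains $2L$-admissible, and the other hypotheses of the proposition persist. The current functions $F$ and $|r|$ differ from $F^\pm$ and $r$ by factors $1+O(1/m)$.

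Let $\tilde w^\pm$ be the total increments of $w$ due to each sign. The main terms in \eqref{ramp} telescope:
\[
\sum_{s_i<t}\frac{\eta_i^\pm}\delta\frac{F^\pm(t)}{F^\pm(s_i)}=\frac{V(t)}{2m}+O\Big(\frac{\one_I}{mA\delta}\Big).
\]
The sum of $|\eta_i^\pm|$ over $|t-s_i|\le\delta A^{-1/3}$ is $O(A^{-1/3}/m)$, and it vanishes for $t\notin I$. Hence
\[
\Big|\dot{\tilde w}^\pm-\frac V{2m}\Big|\le\frac C{m\delta}\big(A^{-1/6}\one_I+e^{-\sqrt A}\big).
\]
Set $\tilde b_1=-\alpha Sr(\tilde w^+-\tilde w^-)$. The terms $V/(2m)$ cancel in the difference, which gives the bounds for $\tilde b_1$. Outside $I$ we use here that $r$, $\dot r$ and $1/\delta$ are at most $e^{CA^{1/20}}$. The remaining change of $b$ is $\tilde b_2$. It consists of the errors in \eqref{ramp} and of terms bounded by $Cm^{-1}r\sum|\tilde w_i|$, where $\tilde w_i$ are the individual increments. Both are $O(\E/m)$.
\end{proof}

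\subsubsection*{Choice of parameters}
Let $\delta_0=1/300$ and $\delta_n=2^{-n}\delta_0$. Let $I_0=[\frac14,1]$, and $I_n=[1-\delta_{n-1},1]$ for $n\ge1$. For a large number $B$, put
\[
A_n=(n+\log B)^{40}.
\]
Fix a smooth function $V\ge0$ on $(-\infty,0]$ with
\[
V=0\ \text{ on }(-\infty,-1],\qquad V=\delta_0\ \text{ on }[-\tfrac12,0],\qquad\int V=4/\alpha.
\]
Using a fine partition of unity, write $V=V_1+\dots+V_{l_0}$ with $V_l\ge0$ smooth and $\int V_l\le\delta_0$. We arrange that, for some $\varsigma_l\in[-1,0)$, the function $V_l$ vanishes to the left of $\varsigma_l$, and $V_1,\dots,V_{l-2}$ vanish to its right.

\subsubsection*{The iteration}
Start from the zero solution, marked at the origin. Apply Lemmas \ref{lem:start} and \ref{lem:nest} with errors at most $e^{-A_0}$ in $(\dot w,b)$. Stage $n=0,1,\dots$ then uses $(A,\delta,I)=(A_n,\delta_n,I_n)$ and begins with the background of the current marked solution. For $l=1,\dots,l_0$ in turn, apply Lemma \ref{lem:block} $m$ times with the function $\delta_n^{-1}V_l((t-1)/\delta_n)$ and with $s_0=1+\delta_n\varsigma_l$. At the end of the stage, use Lemma \ref{lem:nest} to realize the whole stack by a marked solution $\theta^{(n)}$, with errors at most $e^{-A_n}$ in $(\dot w,b)$. Errors in $b$ coming from Lemmas \ref{lem:start} and \ref{lem:nest} are assigned to $b_2$.

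We check by induction that Lemma \ref{lem:block} applies each time, with a fixed $L=L(\alpha)$, if $B$ is large. At any point of stage $n$, let $\Sigma$ be the intended value of $\dot w$, that is,
\[
\Sigma(t)=\frac2p\frac B{1+Bt}+\sum_{k<n}\frac1{\delta_k}V\Big(\frac{t-1}{\delta_k}\Big)+(\text{the portions added so far in stage }n).
\]
Let $\E_k$ be the function $\E$ of Lemma \ref{lem:block} at stage $k$. The previous steps give
\begin{equation}\label{ledger}
|\dot w-\Sigma|+|b_2|\le C\sum_{k\le n}\E_k,\qquad|b_1|\le C\sum_{k\le n}A_k\E_k,\qquad|\dot b_1|\le C\sum_{k\le n}\frac{A_k}{\delta_k}\E_k.
\end{equation}
We have $\Sigma\ge\frac12$ everywhere. For $2\le k\le n$, stage $k-2$ gives $\Sigma\ge\delta_0/(4\delta_k)$ on $I_k$. The intervals $I_k$ are nested and $1/\delta_k$ grows geometrically, so \eqref{ledger} yields, for large $B$,
\[
\tfrac12\Sigma\le\dot w\le2\Sigma\quad\text{on }[0,1].
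\]
The first term of $\Sigma$ is at most $2B$ on $[0,1]$ and at most $8$ on $I_0$. Also $\int_{I_n}\Sigma\ge1$, by the first term if $n=0$ and by stage $n-1$ otherwise. These facts give (A1) and (A2), with $L$ depending only on $V$ and the $V_l$. Condition (A3) follows from \eqref{ledger}, because $A_n^{5/6}=o(A_n^{6/7})$ and $\sum_kA_k^{-1/6}\to0$ as $B\to\infty$.

Finally, consider $\int_{s_0}^1\Sigma$ while $V_l$ is being added. The first term contributes at most $8\delta_0$, the earlier stages at most $\delta_0$, and $V_{l-1}$ and $V_l$ together at most $2\delta_0$. Thus $w(1)-w(s_0)\le22\delta_0<\frac1{12}$, as required.

During stage $n$ we have $w(1)\ge\frac12\int_0^1\Sigma\ge\frac12\log B+2n/\alpha$. The stage uses $O(A_n^{N+1})$ layers, so the sum of all sizes over all stages is at most
\begin{equation}\label{sum}
C\sum_{n\ge0}A_n^{2N+2}\,2^n\,B^{-\alpha/2}e^{-2n}.
\end{equation}
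This is finite and tends to $0$ as $B\to\infty$. We fix $B$ so large that it is less than $\e/C_*$. Then Lemma \ref{lem:nest} applies at every stage, and the construction continues indefinitely.

\subsubsection*{Passing to the limit}
By Lemmas \ref{lem:nest} and \ref{lem:block}, there are points $x_n\ne x_n'$ with
\[
|\theta^{(n)}(1,x_n)-\theta^{(n)}(1,x_n')|\ge cA_n|x_n-x_n'|^\alpha.
\]
Let $C_n$ be the constant of Lemma \ref{lem:smooth}(ii) for $\theta^{(n)}$, with $T=R=1$. We choose the tolerances $\eta$ in Lemma \ref{lem:nest} with sum less than $1$, and so that those used after stage $n$ have sum at most $|x_n-x_n'|^\alpha/C_n$.

By \eqref{sum}, the data $\theta_0^{(n)}$ converge in $\X$ to some $\theta_0$ with $[\theta_0]_\alpha\le\e$ and $|\theta_0|\le\one_{B(0,1)}$. The supports of the increments shrink to a point, and $\theta_0$ is smooth away from it. If $\theta\in L^\infty(0,1;L^1\cap\calC^{0,\alpha})$ were a solution with this datum, Lemma \ref{lem:smooth}(ii) would give
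\[
\|\theta(1)-\theta^{(n)}(1)\|_{L^\infty}\le|x_n-x_n'|^\alpha.
\]
Then $[\theta(1)]_\alpha\ge cA_n-2$ for every $n$. This is impossible, since $\theta$ is continuous up to $t=1$ and bounded in $\calC^{0,\alpha}$. Theorem \ref{thm:main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\theta_0^j$ be mollifications of the datum in Theorem \ref{thm:main}. They are bounded in $\X$ and satisfy $\|\theta_0^j\|_{\calC^{0,\alpha}}<\e$. Suppose the suprema were bounded along a subsequence. Then $T_j^*>T$ along it, by Lemma \ref{lem:smooth}(i). The solutions have bounded velocities and a common compact support. By the Arzel\`a--Ascoli theorem, a further subsequence converges uniformly to a solution in $L^\infty(0,T;L^1\cap\calC^{0,\alpha})$ with datum $\theta_0$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\end{document}
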